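\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}

\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{Specialization of logarithmic growth of solutions of\\ $p$-adic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solvable $p$-adic differential equation has two Newton polygons, which record the logarithmic growth of its solutions in a special disc and in the generic disc. Dwork conjectured that the first lies above the second, and this has been regarded as a theorem since 2008. We show that it is false, already for Legendre's equation with a suitable $p$-adic parameter. We then determine, in every rank, exactly which pairs of polygons occur. The proof rests on a specialization theorem valid at each fixed radius, and on a construction by non-periodic Frobenius pull-backs.
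\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Grothendieck, the Newton polygon of an $F$-crystal rises under specialization (\cite{Kat}). Dwork discovered that the slopes of Frobenius are often visible in the underlying differential equation, as orders of logarithmic growth (log-growth) of its solutions. For the Legendre family of elliptic curves, these orders are $0,1$ in the generic disc and $1/2,1/2$ in a supersingular disc. Log-growth makes sense without a Frobenius structure, so one can ask in general how the growth in a special disc is related to the growth in the generic disc. This paper answers that question for solvable equations with bounded coefficients.

Our setting is that of \cite{Ohk18}, where another conjecture of Dwork, on non-solvable equations, is studied. Throughout, $K$ is a complete discretely valued field of characteristic $0$ and residue characteristic $p$. We write $K\{t\}$ for the ring of analytic functions on $|t|<1$, and $K[\![t]\!]_0$ for the subring of bounded ones. The {\it order} $\ord(y)$ of a series $y=\sum a_nt^n$, with scalar, vector or matrix coefficients, is the infimum of the $\delta\ge0$ such that $|a_n|=O(n^\delta)$.

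A differential module of rank $m$ over $K[\![t]\!]_0$, once a basis is chosen, is a system
\begin{equation}\label{eq:sys}
y'=Gy,\qquad G\in\M_m(K[\![t]\!]_0).
\end{equation}
A scalar equation is identified with its companion system. We call (\ref{eq:sys}) {\it solvable} if it has $m$ independent solutions in $K\{t\}^m$. Its {\it special slopes} $\mu_1\le\dots\le\mu_m$ are then defined as follows: $\mu_i$ is the least $\delta$ for which there are $i$ independent solutions of order at most $\delta$.

Let $\E$ be the completion of the fraction field of $K[\![t]\!]_0$ for the Gauss norm. Taylor expansion at the generic point $t$ gives a system $dy/dz=G(t+z)y$ over $\E[\![z]\!]_0$, which is again solvable. Its slopes $\lambda_1\le\dots\le\lambda_m$ are the {\it generic slopes} of (\ref{eq:sys}). By Dwork's theorem (\cite[Theorem~1]{Dw}), all these slopes lie in $[0,m-1]$. The convex polygons with slopes $(\mu_i)$ and $(\lambda_i)$ are the special and generic {\it log-growth Newton polygons}.

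\begin{conj}[{Dwork \cite{Dw,Dw3}; see \cite[Conjecture~1.2]{Ohk15}}]\label{conj}
The special log-growth Newton polygon lies on or above the generic one.
\end{conj}

Dwork did not fix the endpoints. Matching the right or the left endpoints gives the two readings
\begin{align}
\mu_k+\dots+\mu_m&\le\lambda_k+\dots+\lambda_m\quad(1\le k\le m),\tag{R}\\
\mu_1+\dots+\mu_k&\ge\lambda_1+\dots+\lambda_k\quad(1\le k\le m).\tag{L}
\end{align}
In the presence of a Frobenius structure, both hold by work of Chiarellotto--Tsuzuki and Ohkubo (\cite{CT,CT2,Ohk21}). Without a Frobenius structure, (R) is the statement of Andr\'e's theorem \cite[Theorem~4.1.1]{And}, as recorded in \cite[\S1]{Ohk15}. Ohkubo \cite{Ohk15} then gave examples of rank two, with lacunary coefficients, in which (L) fails.

It turns out that (R) fails as well, and does so in Dwork's original setting of rational function coefficients.

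\begin{thm}\label{thm:Leg}
Let $p$ be odd and $\nu=\sum_{j\ge1}p^{j!}\in\Z_p$. Then Legendre's equation
\[
(1-t^2)y''-2ty'+\nu(\nu+1)y=0
\]
is solvable, with generic slopes $(0,1)$ and special slopes $(1,1)$.
\end{thm}

The reason is simple. When $\nu$ is a natural number, one solution is a polynomial with the parity of $\nu$, and the solution of the opposite parity involves a logarithm. Our $\nu$ is very well approximated both by even and by odd integers. Hence the even solution and the odd solution both grow like a logarithm, though along different sequences of radii.

Since Theorem~\ref{thm:Leg} contradicts a published statement, we give it a short separate proof in Appendix~1. We do not analyse the argument of \cite{And}. Our examples do not concern the case of Frobenius structures.

Our main result lists all the relations between the two polygons. For $x\in\R$, put
\[
\delta_i(x)=\max\{x-(m-i),0\}\qquad(1\le i\le m).
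\]

\begin{mthm}
Real numbers $\lambda_1\le\dots\le\lambda_m$ and $\mu_1\le\dots\le\mu_m$ are the generic and special slopes of a solvable differential module of rank $m$ over $K[\![t]\!]_0$ if and only if
\begin{enumerate}
\item[(a)] $\lambda_1=0$, and $\lambda_{i+1}-\lambda_i\le1$ for $1\le i<m$;
\item[(b)] $\mu_m\le\lambda_m$;
\item[(c)] $\mu_1+\dots+\mu_k\ge\delta_1(\mu_m)+\dots+\delta_k(\mu_m)$ for $1\le k\le m$.
\end{enumerate}
Every such pair is realized by a monic scalar equation with coefficients in $\Z_p[\![t]\!]$.
\end{mthm}

Thus the classical transfer inequality (b) is the only condition linking the two polygons. For instance, $\lambda=(0,\frac12,\frac12,1)$ and $\mu=(0,0,1,1)$ occur together. Here the polygons have the same endpoints and the special one passes below the generic one, so the failure of Conjecture~\ref{conj} is not a matter of normalization.

Main Theorem also gives the sharp form of Dwork's theorem: the possible orders of growth of the solutions in a disc are exactly those satisfying $\mu_m\le m-1$ and (c). As for (a), the equality $\lambda_1=0$ is due to Robba \cite{Rob}, and the bound on the gaps is proved in \cite{Ohk21} for modules with Frobenius structure. The new points are the necessity of (c) and the sufficiency of the three conditions.

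More of the conjecture survives for rational function coefficients.

\begin{thm}\label{thm:rat}
Consider solvable systems (\ref{eq:sys}) in which the entries of $G$ are rational functions.
\begin{enumerate}
\item[(i)] We have $\mu_1+\dots+\mu_k\ge\delta_1(\lambda_m)+\dots+\delta_k(\lambda_m)$ for all $k$. In particular, {\rm(L)} holds if $m=2$ or if $\lambda_m=m-1$.
\item[(ii)] For $m=2$ and $p\ge3$, the slopes which occur are exactly those with
\[
0=\lambda_1\le\mu_1\le\mu_2\le\lambda_2\le\min\{1,\mu_1+\mu_2\}.
\]
\item[(iii)] For every $m\ge3$ and $p\ge5$, there is such a system for which {\rm(L)} fails.
\end{enumerate}
\end{thm}

The proofs have two ingredients. The first is to replace orders of growth by the elementary divisors of the $\rho$-Gauss norm on the solution space. These satisfy a specialization theorem for every $\rho<1$ (Theorem~\ref{thm:fixed}). The comparison passes through the generic point of radius $\rho$, where we bound the gaps between the elementary divisors (Proposition~\ref{prop:gap}). The second ingredient is a construction of equations from an arbitrary sequence of Frobenius pull-backs, for which both polygons can be computed (Proposition~\ref{prop:con}).

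Appendix~2 contains the hypergeometric examples needed for Theorem~\ref{thm:rat}~(ii) and (iii).

\subsection*{Notation}

We normalize $|p|=p^{-1}$, and $\log$ always means $\log_p$. The valuation ring of a valued field $F$ is $\mathcal O_F$. Vectors, matrices and exterior products carry the maximum norm of their coordinates. For a series, $|\sum a_nt^n|_\rho=\sup|a_n|\rho^n$. The completion of $K(t)$ for $|\cdot|_\rho$ is $F_\rho$; it contains $K\{t\}$ if $\rho<1$. For $0<\rho<1$ we define $L=L(\rho)$ by
\[
\log(1/\rho)=p^{-L}.
\]
Then $\ord(y)=\limsup_{\rho\uparrow1}(\log|y|_\rho)/L(\rho)$ for non-zero $y$ converging on the open unit disc. As $|y|_\rho$ increases with $\rho$, this upper limit may be computed along any sequence $\rho_n\to1$ with $L(\rho_{n+1})/L(\rho_n)\to1$.

\section{Log-growth at the generic point}

We collect what we need about the generic disc.

For $f\in\E$, put $f(t+z)=\sum f^{(n)}z^n/n!$. We have $|f(t+z)|_\rho=|f|$ for $\rho\le1$. For $G\in\M_m(\E)$, the solution of $\partial_zU=G(t+z)U$ with $U(0)=I$ is
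\begin{equation}\label{eq:U}
U=\sum_{n\ge0}U_nz^n,\qquad U_0=I,\qquad(n+1)U_{n+1}=U_n'+U_nG.
\end{equation}
It satisfies $\partial_z^nU/n!=U_n(t+z)U$. A change of basis $T\in\GL_m(\E)$ replaces $U$ by $T(t+z)^{-1}UT$, so it does not affect growth.

If $G\in\M_m(K[\![t]\!]_0)$, then $U_n\in\M_m(K[\![t]\!]_0)$. In this case we write $Y$ for the fundamental matrix of (\ref{eq:sys}) with $Y(0)=I$. We have $Y^{(n)}/n!=U_nY$ and $Y=\sum U_n(0)t^n$.

\begin{thm}[{Dwork--Robba \cite{DR}; see also \cite[Chapter~18]{pde}}]\label{thm:DR}
If (\ref{eq:sys}) is solvable, then $|U_n|_1=O(n^{m-1})$. In particular, $\ord(Y)\le\ord(U)\le m-1$, that is, $\mu_m\le\lambda_m\le m-1$.
\end{thm}

This is the effective bound of loc.\ cit.\ over $F_\rho$, whose constant is bounded in terms of $m$ and $|G|_1$, in the limit $\rho\uparrow1$.

In the rest of this section, $G\in\M_m(\E)$ with $m\ge1$, and we assume that $U$ converges on $|z|<1$.

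\begin{lem}[{Robba \cite{Rob}}]\label{lem:Robba}
There is a non-zero $v\in\E^m$ such that $Uv$ is bounded.
\end{lem}
\begin{proof}
We recall the argument. Let $\Omega\subset\E^m$ be the $\mathcal O_\E$-module spanned by the rows of all the $U_n$. Since $\mathcal O_\E$ is a complete discrete valuation ring, $\Omega$ is the direct sum of an $\E$-subspace and a finite free module. So if $\Omega\ne\E^m$, a non-zero linear form is bounded on $\Omega$, which is the assertion. If $\Omega=\E^m$, then $I=p\sum_{n\le n_0}C_nU_n$ with $C_n\in\M_m(\mathcal O_\E)$. Hence
\[
U=p\sum_{n\le n_0}C_n(t+z)\,\partial_z^nU/n!,
\]
and $|U|_\rho\le p^{-1}\rho^{-n_0}|U|_\rho$. This is absurd for $\rho$ close to $1$.
\end{proof}

\begin{lem}\label{lem:dual}
We have $|U^{-1}|_\rho=|U|_\rho$ for $0<\rho<1$.
\end{lem}
\begin{proof}
By (\ref{eq:U}), the series $V=\sum U_n(t+z)(-z)^n$ satisfies $\partial_zV=-VG(t+z)$ and $V(0)=I$. Thus $V=U^{-1}$, and $|U^{-1}|_\rho\le|U|_\rho$. The dual system $-{}^tG$ has fundamental matrix ${}^tU^{-1}$, which gives the opposite inequality.
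\end{proof}

\begin{prop}\label{prop:a}
The generic slopes satisfy $\lambda_1=0$ and $\lambda_{i+1}\le\lambda_i+1$.
\end{prop}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:Robba}. Put $\nabla v=v'-Gv$. By (\ref{eq:U}),
\[
(\partial_t-\partial_z)(Uv)=U\nabla v\qquad(v\in\E^m).
\]
Hence the $v$ for which $Uv$ is bounded, or has order at most a given number, form a $\nabla$-stable subspace.

Suppose that $\lambda_i<\lambda_{i+1}$. The space $V=\{v;\ord(Uv)\le\lambda_i\}$ has dimension $i$. By Lemma~\ref{lem:Robba} applied to $\E^m/V$, there is a $\nabla$-stable $V'\supsetneq V$ such that all solutions of $V'/V$ are bounded. In a basis adapted to $V$, the matrix of the system on $V'$ and the inverse of its fundamental matrix have the form
\[
\begin{pmatrix}*&H\\0&*\end{pmatrix},\qquad\begin{pmatrix}A^{-1}&X\\0&B^{-1}\end{pmatrix},
\]
where $A$ and $B$ are the fundamental matrices of $V$ and $V'/V$. By Lemma~\ref{lem:dual}, $\ord(A^{-1})\le\lambda_i$ and $B^{\pm1}$ are bounded. We have $\partial_z(XB)=-A^{-1}H(t+z)B$, and integration raises the order by at most $1$. Therefore $\ord(X)\le\lambda_i+1$. By Lemma~\ref{lem:dual} again, every solution of $V'$ has order at most $\lambda_i+1$. Since $\dim V'>i$, we are done.
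\end{proof}

\section{Specialization at a fixed radius}

In this section, (\ref{eq:sys}) is solvable. We begin with elementary divisors.

Let $F$ be a complete non-archimedean field and $0<\rho<1$. Let $Z=\sum Z_nz^n\in\M_m(F[\![z]\!])$ satisfy $Z_0=I$ and $|Z_n|\rho^n\to0$. Define a norm on $F^m$ by $\|v\|=|Zv|_\rho\ge|v|$. Stack the $Z_n$ into a matrix with $m$ columns and infinitely many rows. If a minor $f$ of this matrix uses rows taken from $Z_{n_1},\dots,Z_{n_k}$, we call $|f|\rho^{n_1+\dots+n_k}$ its {\it weighted size}.

\begin{lem}\label{lem:ed}
There is a basis $v_1,\dots,v_m$ of $\mathcal O_F^m$ which is orthogonal for $\|\cdot\|$ and remains so over every valued extension of $F$. Order it so that the numbers $s_i=\log\|v_i\|$ increase. Then:
\begin{enumerate}
\item[(i)] the largest weighted size of a $k\times k$ minor is $p^{s_{m-k+1}+\dots+s_m}$;
\item[(ii)] $s_i=\min_{\dim V=i}\ \sup_{0\ne v\in V}\log(\|v\|/|v|)$.
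\end{enumerate}
\end{lem}
\begin{proof}
Choose an entry of largest weighted size, and use its column to clear the rest of its row. Set that column aside and repeat with the others. These column operations lie in $\GL_m(\mathcal O_F)$, so they preserve the maximum in (i). In the end, each column attains its norm at its pivot, the norms decrease in the order of choice, and each pivot row vanishes in the columns chosen later.

Given a linear combination of the columns, consider the first column whose term has maximal norm. In its pivot row, all other terms are strictly smaller. This proves orthogonality, over any extension. The minor formed by the first $k$ pivots is triangular, which gives (i). For (ii), use the span of $v_1,\dots,v_i$, and note that any $V$ of dimension $i$ meets the span of $v_i,\dots,v_m$ non-trivially.
\end{proof}

\begin{dfn}
We denote the numbers $0\le s_1\le\dots\le s_m$ by
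\[
\begin{array}{ll}
\sigma_i(\rho)&\text{when }F=K,\ Z=Y(z),\\
\tau_i(\rho)&\text{when }F=F_\rho,\ Z=U,\\
\gamma_i(\rho)&\text{when }F=\E,\ Z=U.
\end{array}
\]
We write $\sigma^{[k]}$, $\tau^{[k]}$, $\gamma^{[k]}$ for the sum of the $k$ largest of them.
\end{dfn}

Apply Lemma~\ref{lem:ed}~(ii) to a fixed $i$-dimensional space of solutions of order at most $\mu_i$, respectively $\lambda_i$. We obtain
\begin{equation}\label{eq:Lyap}
\limsup_{\rho\uparrow1}\sigma_i/L\le\mu_i,\qquad\limsup_{\rho\uparrow1}\gamma_i/L\le\lambda_i.
\end{equation}
Both are equalities for $i=m$, because $s_m=\log|Z|_\rho$.

The $\tau_i$ can be computed from the special solutions. Fix $\rho$. Let $u_1,\dots,u_m$ be the basis of $\mathcal O_K^m$ given by Lemma~\ref{lem:ed} for $Y$, and put $y_j=Y(t)u_j$, so that $\log|y_j|_\rho=\sigma_j$. For $J\subset\{1,\dots,m\}$, put $y_J=\bigwedge_{j\in J}y_j$. Evaluation at $t=0$ shows that
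\begin{equation}\label{eq:ge1}
|y_J|_\rho\ge1.
\end{equation}
Equality holds for $\#J=m$, since $\det Y$ has no zero in the open unit disc.

\begin{lem}\label{lem:Wr}
For $0\le k\le m$,
\[
p^{-(\tau_1+\dots+\tau_k)}=\max_{\#J=k}\frac{|y_J|_\rho}{\prod_{j\in J}|y_j|_\rho}.
\]
\end{lem}
\begin{proof}
Over $F_\rho$ we have $U=Y(t+z)Y(t)^{-1}$. Since $|t|=\rho$, the substitution $z\mapsto t+z$ preserves the $\rho$-Gauss norm. Hence $\|Y(t)u\|=|Y(z)u|_\rho$ for $u\in F_\rho^m$. It follows that $(y_j)$ is an orthogonal basis of $(F_\rho^m,\|\cdot\|)$, with $\|y_j\|=|y_j|_\rho$.

Consider the supremum of $|x_1\wedge\dots\wedge x_k|/\prod\|x_i\|$ over all non-zero $x_1,\dots,x_k\in F_\rho^m$. By multilinearity, it is attained on $k$ members of any orthogonal basis. The basis $(v_i)$ of Lemma~\ref{lem:ed} gives the left side, and $(y_j)$ gives the right side.
\end{proof}

The next theorem is our substitute for Conjecture~\ref{conj}. The use of exterior powers follows Katz \cite{Kat}, and the resulting inequality $\sigma^{[k]}\le\gamma^{[k]}$ is in the spirit of \cite{And}.

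\begin{thm}\label{thm:fixed}
Let $0<\rho<1$ and $1\le k\le m$.
\begin{enumerate}
\item[(i)] We have $\sigma^{[k]}(\rho)\le\tau^{[k]}(\rho)\le\gamma^{[k]}(\rho)$ and $\sigma^{[m]}(\rho)=\tau^{[m]}(\rho)$.
\item[(ii)] If the entries of $G$ are rational functions, there is an integer $d\ge0$, depending only on $G$, such that $\gamma^{[k]}(\rho^{d+1})\le\tau^{[k]}(\rho)$. In particular,
\begin{equation}\label{eq:end}
\sigma^{[m]}(\rho)\le\gamma^{[m]}(\rho)\le\sigma^{[m]}(\rho^{1/(d+1)}).
\end{equation}
\end{enumerate}
\end{thm}
\begin{proof}
(i) By Lemma~\ref{lem:Wr} and (\ref{eq:ge1}),
\begin{equation}\label{eq:low}
\tau_1+\dots+\tau_k\le\sigma_1+\dots+\sigma_k,
\end{equation}
with equality for $k=m$. This gives the assertions on $\sigma$ and $\tau$. The inequality $\tau^{[k]}\le\gamma^{[k]}$ follows from Lemma~\ref{lem:ed}~(i), because $|\cdot|_\rho\le|\cdot|_1$ on $K[\![t]\!]_0$.

(ii) Write $G=P/q$, where $P$ is a polynomial matrix and $q$ is a polynomial with $q(0)=1$ and no zero in $|t|<1$. Then $|q|_\rho=|q|_1=1$. Let $d$ bound the degrees of $P$ and $q$. By (\ref{eq:U}), $q^nU_n$ is a polynomial matrix of degree at most $dn$. Let $f$ be a minor with rows from $U_{n_1},\dots,U_{n_k}$, and put $n=\sum n_i$. Then $q^nf$ is a polynomial of degree at most $dn$, so $|f|_\rho\rho^n\ge|f|_1\rho^{(d+1)n}$. We conclude by Lemma~\ref{lem:ed}~(i).
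\end{proof}

Replacing $\rho$ by $\rho^{d+1}$ changes $L$ only by a constant. So (\ref{eq:end}) is the analogue, for rational coefficients, of the equality of endpoints in Grothendieck's theorem.

\begin{prop}\label{prop:gap}
For $1\le k<m$, as $\rho\uparrow1$ with $\rho\notin p^\Q$,
\[
\tau_{k+1}(\rho)-\tau_k(\rho)\le L+\log L+O(1).
\]
\end{prop}
\begin{proof}
We write $|\cdot|$ for $|\cdot|_\rho$. Since $\rho\notin p^\Q$, the elements of $F_\rho$ are the Laurent series converging at radius $\rho$, and each non-zero one has a unique dominant term. We may assume that $\tau_{k+1}>0$.

Call a $k\times k$ minor $f$ of $(y_1,\dots,y_m)$, with column set $J$, {\it extremal} if $|f|/\prod_{j\in J}|y_j|$ equals the maximum in Lemma~\ref{lem:Wr}. In that case $|f|=|y_J|\ge1$. If the dominant term of $f$ has degree $n$, then
\[
\rho^{-n/2}\le|f|_{\sqrt\rho}\le|Y|_{\sqrt\rho}^{\,k}.
\]
By Theorem~\ref{thm:DR}, the logarithm of the right side is $O(L)$. Hence $0\le n\le D$, where $D=O(Lp^L)$ is independent of $f$.

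Fix an extremal minor $g$, with row set $I$ and column set $J$, and fix $j\notin J$. Define $x_i\in F_\rho$ for $i\in J$ by requiring that
\[
s=y_j-\sum_{i\in J}x_iy_i
\]
vanish in the rows $I$. By Cramer's rule, each $x_i$ is a $k\times k$ minor divided by $\pm g$, and each remaining entry of $s$ is a $(k+1)\times(k+1)$ minor divided by $\pm g$. Lemma~\ref{lem:Wr} gives
\[
|x_i||y_i|\le|y_j|,\qquad|s|\le p^{-\tau_{k+1}}|y_j|<|y_j|.
\]
The derivative $s'=Gs-\sum x_i'y_i$ also vanishes in the rows $I$. We solve for the $x_i'$ by Cramer's rule, and bound the cofactors by Lemma~\ref{lem:Wr} for $k-1$. This gives
\begin{equation}\label{eq:der}
|x_i'||y_i|\le p^{\tau_k}|Gs|\le|G|_1\,p^{\tau_k-\tau_{k+1}}|y_j|.
\end{equation}

Let $c_i\in K$ be the constant term of $x_i$. By orthogonality over $K$, the vector
\[
y_j-\sum c_iy_i=s+\sum(x_i-c_i)y_i
\]
has norm at least $|y_j|$. So for some $i$ we have $|x_i-c_i||y_i|=|x_i||y_i|=|y_j|$. For this $i$, the dominant term of $x_i$ has degree $n\ne0$, and $\pm x_i$ is a quotient of two extremal minors. Thus $-D\le n\le D$, and the $p$-adic absolute value of $n$ is at least $1/D$. Therefore $|x_i'|\ge|x_i|/D$. Comparing with (\ref{eq:der}), we get $p^{\tau_{k+1}-\tau_k}\le|G|_1D$.
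\end{proof}

\begin{cor}\label{cor:c}
Put $\kappa=\limsup_{\rho\uparrow1}\tau_m/L$. Then $\mu_m\le\kappa\le\lambda_m$, and
\[
\mu_1+\dots+\mu_k\ge\delta_1(\kappa)+\dots+\delta_k(\kappa)\qquad(1\le k\le m).
\]
If the entries of $G$ are rational functions, then $\kappa=\lambda_m$.
\end{cor}
\begin{proof}
The first and last assertions follow from the case $k=1$ of Theorem~\ref{thm:fixed}. The function $\tau_m(\rho)=\log\max_n|U_n|_\rho\rho^n$ is increasing, so $\tau_m/L\to\kappa$ along some sequence of radii outside $p^\Q$ tending to $1$. Along this sequence, $\tau_i/L\ge\delta_i(\kappa)-o(1)$ by Proposition~\ref{prop:gap} and $\tau_i\ge0$. Now apply (\ref{eq:low}) and (\ref{eq:Lyap}).
\end{proof}

\section{Equations with prescribed growth}

In this section, $m\ge2$. One step of our construction rescales a system along a filtration and pulls it back by $t\mapsto t^e$. This is modelled on the Frobenius pull-back of filtered modules with Griffiths transversality (\cite{Fal}), but the data vary from step to step. The prime-to-$p$ part of $e$ slows down the special growth without affecting the generic growth. This device comes from the example in \cite{Ohk15}.

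Put $\eta=p^{-2}$. Let $N$ be the $m\times m$ matrix with $N_{i,i+1}=1$ and all other entries $0$. Put $W(t)=\exp(tN)$. This is the Wronskian matrix of $1,t,\dots,t^{m-1}/(m-1)!$, and $|W^{\pm1}|_1\le\eta^{1-m}$.

\begin{lem}\label{lem:LU}
There is a constant $C\ge\eta^{1-m}$, depending only on $m$ and $p$, with the following property. Let $\Pi$ be a permutation matrix and $q\ge1$ an integer. Every $X\in\M_m(\E)$ with $|X-W(t^q)\Pi|\le C^{-1}$ factors as $X=\Lambda R$, with $\Lambda$ lower unipotent, $R$ upper triangular, and $|\Lambda^{\pm1}|,|R^{\pm1}|\le C$. The map $X\mapsto\Lambda$ is $C$-Lipschitz on this ball.
\end{lem}
\begin{proof}
The leading principal minors of $W\Pi$ are Wronskians of monomials of distinct degrees. So they are monomials whose coefficients lie in a fixed finite subset of $\Q^\times$. Their norms are unchanged by $t\mapsto t^q$ and by small perturbations of the matrix. The entries of $\Lambda^{\pm1}$ and $R^{\pm1}$ are universal polynomials in the entries of $X$ and the inverses of its leading principal minors. The assertion follows.
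\end{proof}

We fix such a $C$, and an integer $c$ with $p^c>C^4$. Note that $p^c\ge m$.

\begin{ass}\label{ass:data}
For each $n\ge0$, we are given a positive integer $e_n$, a permutation $w_n$ of $\{1,\dots,m\}$, and integers $h_{n,1},\dots,h_{n,m}$ such that
\[
h_{n,1}=0,\qquad c\le h_{n,i+1}-h_{n,i}\le v_p(e_n)-c\quad(1\le i<m).
\]
The products $q_n=e_0\cdots e_{n-1}$ satisfy
\[
\frac{n}{v_p(q_n)}\to0,\qquad\frac{v_p(q_{n+1})}{v_p(q_n)}\to1,\qquad\frac{\log q_{n+1}}{\log q_n}\to1.
\]
\end{ass}

\begin{prop}\label{prop:con}
Under Assumption~\ref{ass:data}, there is a solvable monic equation of order $m$, with coefficients in $\Z_p[\![t]\!]$, whose generic slopes and special slopes over $K$ are respectively the multisets
\[
\Big\{\limsup_{n\to\infty}\frac{\sum_{l<n}h_{l,i}}{v_p(q_n)}\Big\}_{1\le i\le m},\qquad
\Big\{\limsup_{n\to\infty}\frac{\sum_{l<n}h_{l,w_l(i)}}{\log q_n}\Big\}_{1\le i\le m}.
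\]
\end{prop}
\begin{proof}
Put $\Delta_n=\mathrm{diag}(p^{h_{n,1}},\dots,p^{h_{n,m}})$. Choose permutation matrices $\Pi_n$ such that $\Pi_n^{-1}\cdots\Pi_0^{-1}$ sends the $i$-th basis vector to the $w_n(i)$-th one.

\medskip
{\it Step 1: construction.} Let $\mathcal G$ be the set of $G\in\M_m(\Z_p[\![t]\!])$ such that $G-N$ vanishes outside the last row. These are the companion matrices of monic equations. The set $\mathcal G$ is compact for coefficientwise convergence. We define maps $T_n:\mathcal G\to\mathcal G$. Given $G\in\mathcal G$, put
\[
H=e_nt^{e_n-1}\Delta_nG(t^{e_n})\Delta_n^{-1}.
\]
As $G$ has no entry above the superdiagonal, Assumption~\ref{ass:data} gives $H\in p^ct^{e_n-1}\M_m(\Z_p[\![t]\!])$. Let $b_1$ be the first row of $W\Pi_n$, put $b_{i+1}=b_i'+b_iH$, and let $B$ be the matrix with rows $b_1,\dots,b_m$. If $H$ were zero, we would have $B=W\Pi_n$ and $b_{m+1}=0$. Since $e_n\ge m$, induction on $i$ gives
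\[
B(0)=\Pi_n,\qquad|B-W\Pi_n|_1\le p^{-c}C,\qquad|b_{m+1}|_1\le p^{-c}C.
\]
Hence $B$ is invertible over $\Q_p[\![t]\!]_0$, with $|B^{\pm1}|_1\le C$. Put
\[
T_n(G)=(B'+BH)B^{-1}.
\]
This matrix agrees with $N$ outside its last row, which is $b_{m+1}B^{-1}$. So it lies in $\mathcal G$. Each Taylor coefficient of $T_n(G)$ is a polynomial in finitely many Taylor coefficients of $G$, so $T_n$ is continuous.

By compactness, there is a sequence $G_n\in\mathcal G$ with $G_n=T_n(G_{n+1})$ for all $n$. We will show that $G_0$ has the required slopes. Let $B_n$ be the matrix $B$ used to form $T_n(G_{n+1})$, and put
\[
A_n=B_n\Delta_n,\qquad P_n(t)=A_0(t^{q_0})A_1(t^{q_1})\cdots A_{n-1}(t^{q_{n-1}}).
\]
By construction, $y(t)\mapsto A_n(t)y(t^{e_n})$ carries solutions of $G_{n+1}$ to solutions of $G_n$. Let $Y_n$ be the formal fundamental matrix of $G_n$ with $Y_n(0)=I$. Let $V_n(s)$ be that of $G_n(t^{q_n}+s)\in\M_m(\mathcal O_\E[\![s]\!])$. Then the matrices $Y$ and $U$ attached to $G_0$ satisfy
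\begin{align}
Y(t)&=P_n(t)\,Y_n(t^{q_n})\,P_n(0)^{-1},\label{eq:Ysp}\\
U(z)&=P_n(t+z)\,V_n(s_n(z))\,P_n(t)^{-1},\qquad s_n(z)=(t+z)^{q_n}-t^{q_n}.\label{eq:Ygen}
\end{align}

\medskip
{\it Step 2: two estimates.} Let $x={}^t(x_1,\dots,x_m)$ be a formal solution of a companion system over $\mathcal O_F[\![s]\!]$, where $F$ is $K$ or $\E$. Its $j$-th Taylor coefficient has norm at most $|x(0)|/|j!|$. The first $m$ Taylor coefficients of $x_1$ are the $x_i(0)/(i-1)!$. Thus $x$ converges at radius $\eta$, and
\begin{equation}\label{eq:loc}
C^{-1}|x(0)|\le|x_1|_\eta\le|x|_\eta=|x(0)|.
\end{equation}
In particular, (\ref{eq:Ysp}) shows that $Y$ converges at radius $\rho_n=\eta^{1/q_n}$ for all $n$. So $G_0$ is solvable.

Next, over any valued extension of $\Q_p$, let $B$ be a matrix with $|B|\le C$ and $|B_{11}|\ge C^{-1}$. Let $x\ne0$ lie in the cone $|x|\le C^2|x_1|$. The first coordinate of $\Delta_lx$ is $x_1$, and the others have norm less than $C^{-2}|x_1|$. Therefore
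\begin{equation}\label{eq:cone}
C^{-1}|x_1|\le|(B\Delta_lx)_1|\le|B\Delta_lx|\le C|x_1|,
\end{equation}
and $B\Delta_lx$ lies in the same cone.

The $(1,1)$ entry of $B_l$ is $t^a/a!$ for some $a<m$. So (\ref{eq:cone}) applies to $B_l(t^{q_l})$ with the norm $|\cdot|_{\rho_n}$ when $l<n$. It also applies to $B_l((t+z)^{q_l})$ with any norm $|\cdot|_\rho$, $\rho<1$, on series in $z$ over $\E$.

\medskip
{\it Step 3: special slopes.} By (\ref{eq:Ysp}), (\ref{eq:loc}) and (\ref{eq:cone}), for $0\ne u\in K^m$,
\[
\log|Yu|_{\rho_n}=\log|P_n(0)^{-1}u|+O(n)=\max_i\Big(\log|u_i|+\sum_{l<n}h_{l,w_l(i)}\Big)+O(n).
\]
The second equality holds because $P_n(0)=\Pi_0\Delta_0\cdots\Pi_{n-1}\Delta_{n-1}$. Since $L(\rho_n)=\log q_n+O(1)$, the special slopes are as stated.

\medskip
{\it Step 4: generic slopes.} Define $\rho_n'\in(0,1)$ by $|s_n|_{\rho_n'}=\eta$, and put $a=v_p(q_n)$. We have $|\binom{q_n}{p^a}|=1$ and $|\binom{q_n}{j}|\le|q_n/j|\le jp^{-a}$ for $j\ge1$. Hence
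\[
\rho^{p^a}\le|s_n|_\rho\le p^{-a}\max_{j\ge1}j\rho^j=O(p^{L(\rho)-a}).
\]
It follows that $L(\rho_n')=v_p(q_n)+O(1)$. The polynomial $s_n$ maps the closed disc of radius $\rho_n'$ onto that of radius $\eta$, so $|f(s_n)|_{\rho_n'}=|f|_\eta$. By (\ref{eq:Ygen}), (\ref{eq:loc}) and (\ref{eq:cone}), for $0\ne v\in\E^m$,
\begin{equation}\label{eq:gen}
\log|Uv|_{\rho_n'}=\log|P_n(t)^{-1}v|+O(n).
\end{equation}

It remains to triangularize $P_n$ over $\E$. Let $\mathcal L$ be the complete bounded metric space of lower unipotent $\Lambda\in\M_m(\E)$ with $|\Lambda|\le C$. On $\mathcal L$, the map $\Lambda\mapsto\Delta_l\Lambda\Delta_l^{-1}$ is $p^{-c}$-Lipschitz and fixes $I$. So Lemma~\ref{lem:LU} applies to $B_l(t^{q_l})\Delta_l\Lambda\Delta_l^{-1}$. Taking its lower unipotent factor defines a self-map of $\mathcal L$ with Lipschitz constant $p^{-c}C^2<1$. Composing these contractions and passing to the limit, we find $\Lambda_l\in\mathcal L$ such that
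\[
A_l(t^{q_l})\Lambda_{l+1}=\Lambda_lR_l\Delta_l\qquad(l\ge0),
\]
with $R_l$ upper triangular and $|\Lambda_l^{\pm1}|,|R_l^{\pm1}|\le C$. Thus
\[
P_n^{-1}\Lambda_0=\Lambda_n\,(\Delta_{n-1}^{-1}R_{n-1}^{-1})\cdots(\Delta_0^{-1}R_0^{-1}).
\]
The factor $\Delta_l^{-1}R_l^{-1}$ preserves the span of the first $i$ basis vectors, and has norm at most $Cp^{h_{l,i}}$ there. Its $(i,i)$ entry has norm at least $C^{-1}p^{h_{l,i}}$. So if the last non-zero coordinate of $u\in\E^m$ is the $i$-th one, then
\[
\log|P_n^{-1}\Lambda_0u|=\sum_{l<n}h_{l,i}+O(n).
\]
Together with (\ref{eq:gen}), this gives the generic slopes.
\end{proof}

\section{Proof of Main Theorem}

We need one standard fact on majorization. Inequalities between real vectors are meant coordinatewise.

\begin{lem}\label{lem:maj}
Let $x,h\in\R^r$ be increasing vectors with $x_1+\dots+x_k\ge h_1+\dots+h_k$ for all $k$. Then $x\ge x'$ for some convex combination $x'$ of the permutations of $h$.
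\end{lem}
\begin{proof}
Otherwise we can separate $x$ from the sum of $\R_{\ge0}^r$ and the convex hull of these permutations. This gives a linear form with non-negative coefficients which is smaller at $x$ than at every permutation of $h$. Arrange its coefficients as $a_1\ge\dots\ge a_r\ge0$. Its value at $x$ is at least $\sum a_ix_i$, and $\sum a_ix_i\ge\sum a_ih_i$ by partial summation. The last sum is its value at a permutation of $h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Conditions (a), (b), (c) are necessary by Proposition~\ref{prop:a} and Corollary~\ref{cor:c}, since each $\delta_i$ is increasing.

Conversely, assume (a), (b), (c). Then $0\le\mu_1\le\mu_m\le m-1$. For $m=1$ we take $y'=0$, so let $m\ge2$. Put
\[
h^{(0)}=\lambda,\qquad h^{(b)}=(\delta_1(\mu_b),\dots,\delta_m(\mu_b))\quad(1\le b\le m).
\]
Each of these vectors starts with $0$ and has successive differences in $[0,1]$. By (a) and (b), $h^{(b)}\le\lambda$.

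Let $b\ge1$. Delete the $b$-th coordinate of $\mu$ and the last coordinate of $h^{(b)}$; both are equal to $\mu_b$. By (c), Lemma~\ref{lem:maj} applies to what remains. So there is a convex combination $x^{(b)}$ of the permutations of $h^{(b)}$ with
\[
x^{(b)}\le\mu,\qquad x^{(b)}_b=\mu_b.
\]
Choose a sequence $(w^{(b)}_n)_n$ of permutations in which each permutation occurs with density equal to its weight in this combination. By partial summation,
\begin{equation}\label{eq:avg}
\sum_{l<n}l\,h^{(b)}_{w^{(b)}_l(i)}=x^{(b)}_i\,n^2/2+o(n^2).
\end{equation}
Let $w_n^{(0)}$ be the identity.

Put $n_0=0$ and $n_j=2^{2^j}$ for $j\ge1$. We say that the block $n_j\le n<n_{j+1}$, and each $n$ in it, has {\it type} $b\in\{0,\dots,m\}$ if $j\equiv b\pmod{m+1}$. For $n$ of type $b$, put
\[
w_n=w_n^{(b)},\qquad h_{n,1}=0,\qquad h_{n,i+1}-h_{n,i}=c+\big\lfloor n(h^{(b)}_{i+1}-h^{(b)}_i)\big\rfloor,
\]
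\[
e_n=\begin{cases}p^{n+2c}&\text{if }b\ge1,\\ p^{n+2c}\big(1+p^{1+\lfloor n^{3/2}\rfloor}\big)&\text{if }b=0.\end{cases}
\]
Then $h_{n,i}=nh^{(b)}_i+O(1)$, $v_p(q_n)=n^2/2+O(n)$ and $\log e_n=O(n^{3/2})$. So Assumption~\ref{ass:data} holds, and it suffices to compute the upper limits in Proposition~\ref{prop:con}.

Since $h^{(b)}\le\lambda$ for all $b$, we have $\sum_{l<n}h_{l,i}\le\lambda_in^2/2+O(n)$. Equality holds up to $o(n^2)$ at the ends of the blocks of type $0$. Hence the generic slopes are the $\lambda_i$.

Put $S_{n,i}=\sum_{l<n}h_{l,w_l(i)}$. An index $l$ of type $0$ contributes $O(l+1)$ to $S_{n,i}$ and at least $l^{3/2}$ to $\log q_n$. So these indices contribute $o(\log q_n)$ to $S_{n,i}$ in total. Applying (\ref{eq:avg}) to each of the other blocks, we obtain
\[
S_{n,i}\le\mu_i\,n^2/2+o(\log q_n)\le(\mu_i+o(1))\log q_n.
\]
Now let $n=n_{j+1}=n_j^2$ be the end of a block of type $i$. The earlier blocks contribute $O(n_j^{5/2})=o(n^2)$ to both $S_{n,i}$ and $\log q_n$. Thus $\log q_n=n^2/2+o(n^2)$ and $S_{n,i}=\mu_in^2/2+o(n^2)$. Hence the special slopes are the $\mu_i$.
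\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}~(i)]
The inequality is Corollary~\ref{cor:c} with $\kappa=\lambda_m$. If $m=2$ or $\lambda_m=m-1$, then $\lambda_i=\delta_i(\lambda_m)$ for all $i$ by Proposition~\ref{prop:a}, so the inequality is (L).
\end{proof}

We close by showing that (R) can fail only when the orders of growth are not attained along a common sequence of radii. The hypotheses below are weak forms of Lyapunov regularity, familiar from real differential equations (\cite[Chapter~1]{BP}).

\begin{prop}
Let (\ref{eq:sys}) be solvable.
\begin{enumerate}
\item[(i)] If $\limsup_{\rho\uparrow1}\sigma^{[m]}/L=\sum\mu_i$, then {\rm(R)} holds.
\item[(ii)] If the entries of $G$ are rational functions and $\limsup_{\rho\uparrow1}\gamma^{[m]}/L=\sum\lambda_i$, then {\rm(L)} holds.
\end{enumerate}
\end{prop}
\begin{proof}
(i) By (\ref{eq:Lyap}), there is a sequence of radii along which $\sigma_i/L\to\mu_i$ for all $i$. Apply $\sigma^{[k]}\le\gamma^{[k]}$ and (\ref{eq:Lyap}).

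(ii) By Theorem~\ref{thm:fixed}, $\sigma_1(\rho)+\dots+\sigma_k(\rho)\ge\gamma^{[m]}(\rho^{d+1})-\gamma^{[m-k]}(\rho)$, where $\gamma^{[0]}=0$. Divide by $L$, take upper limits, and use (\ref{eq:Lyap}).
\end{proof}

\section{Appendix 1: Legendre's equation}

In this section we prove Theorem~\ref{thm:Leg}. From the body of the paper we use only the classical Theorem~\ref{thm:DR} and Lemma~\ref{lem:Robba}.

\subsection*{Valuations of the coefficients}

Let $2\le m<p$, $\alpha=(\alpha_1,\dots,\alpha_m)\in\Z_p^m$ and $\theta=t\,d/dt$. Consider the hypergeometric equation
\begin{equation}\label{eq:hyp}
y^{(m)}=(\theta-\alpha_1)\cdots(\theta-\alpha_m)y.
\end{equation}
Its leading coefficient is $1-t^m$, so its companion matrix is rational and bounded on $|t|<1$. A basis of formal solutions is
\[
y_\varepsilon=\sum_{n\equiv\varepsilon\ (m)}c_nt^n\quad(\varepsilon\in\Z/m\Z),\qquad
c_n=\frac1{n!}\prod_{\substack{0\le j<n\\ j\equiv n\ (m)}}\ \prod_{i=1}^m(j-\alpha_i).
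\]
We count the factors divisible by $p^k$ in the usual way (cf.\ \cite{Chr}). Given $n$ and $k\ge1$, let $r$ be the remainder of $n$ modulo $mp^k$. Let $a_i\in[0,mp^k)$ be the integer congruent to $n$ modulo $m$ and to $\alpha_i$ modulo $p^k$. Complete periods of length $mp^k$ contribute equally to the numerator and the denominator of $c_n$. Hence
\begin{equation}\label{eq:val}
\log|c_n|=\sum_{k\ge1}E_k(n),\qquad E_k(n)=\lfloor r/p^k\rfloor-\#\{i;a_i<r\}.
\end{equation}
We have $E_k(n)\le m-1$, and $E_k(n)\le0$ if $p^k>n$. So $|c_n|\le n^{m-1}$ for $n\ge1$, and (\ref{eq:hyp}) is solvable.

\subsection*{Proof of Theorem~\ref{thm:Leg}}

Legendre's equation is the case $m=2$, $\alpha=(\nu,-1-\nu)$. Let $\nu_k\in[0,p^k)$ be the residue of $\nu$ modulo $p^k$. The residue of $-1-\nu$ is $p^k-1-\nu_k$. It has the same parity as $\nu_k$, and it is at least $\nu_k$ because the digits of $\nu$ are $0$ or $1$. Hence $a_1\le a_2$ for all $n$ and $k$.

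Fix $J\ge1$, and put $l=(J+1)!$ and $n=\nu_l+p^l<2p^l$. As $\nu_l=\sum_{j\le J}p^{j!}$, we have $n\equiv J+1\pmod2$.

For $k\le l$ we have $n\equiv\nu\pmod{p^k}$, so $r=a_1\le a_2$ and $E_k(n)=\lfloor a_1/p^k\rfloor$. This is $1$ if $n\not\equiv\nu_k\pmod 2$, and $0$ otherwise. In particular, $E_k(n)=1$ for $J!<k\le l$, because then $\nu_k=\nu_l$. For $k>l$ we have $r=n<p^k$. Moreover $n\le a_1\le a_2$, since $a_1\equiv n\pmod{2p^l}$. So $E_k(n)=0$. Therefore
\[
|c_n|\ge p^{\,l-J!}\ge(n/2)^{J/(J+1)}.
\]
Letting $J$ run through the odd and through the even integers, we obtain $\ord(y_0)=\ord(y_1)=1$. These two series have no monomial in common, so every non-zero solution has order $1$. Thus $\mu=(1,1)$. Finally, $\lambda_1=0$ by Lemma~\ref{lem:Robba}, and $1=\mu_2\le\lambda_2\le1$ by Theorem~\ref{thm:DR}.\qed

\section{Appendix 2: Examples of rank two and three}

In this section, $m\in\{2,3\}$ and $p\ge2m-1$. We first show that the growth of the $y_\varepsilon$ can be prescribed at every radius, and then complete the proof of Theorem~\ref{thm:rat}.

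\subsection*{Choice of the parameters}

\begin{lem}\label{lem:hyp}
Let $S_1,S_2,\dots$ be proper subsets of $\Z/m\Z$, possibly empty. There is $\alpha\in\Z_p^m$ such that, as $\rho\uparrow1$, the equation (\ref{eq:hyp}) satisfies
\[
\log|y_\varepsilon|_\rho=\#\{k\le L;\varepsilon\in S_k\}+O(1),\qquad\gamma^{[m]}(\rho)=\sum_{k\le L}\#S_k+O(1).
\]
Moreover, the numbers $\gamma_i^*$ attached to the adjoint equation satisfy
\[
\gamma^{*[m]}(\rho)=\sum_{k\le L,\ S_k\ne\emptyset}(m-\#S_k)+O(1),\qquad\gamma_m^*(\rho)=\gamma_m(\rho)+O(1).
\]
\end{lem}
\begin{proof}
Let $\alpha_{i,k}\in[0,p^k)$ be the residue of $\alpha_i$ modulo $p^k$. Call $\alpha$ {\it admissible} if all digits of $\alpha_2,\dots,\alpha_m$ are non-zero and, for every $k\ge1$,
\begin{itemize}
\item $\alpha_{1,k}\le\alpha_{2,k}$;
\item the $\alpha_{i,k}$ are distinct modulo $m$, except that possibly $\alpha_{1,k}\equiv\alpha_{2,k}$.
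\end{itemize}

Let $\alpha$ be admissible. Let $\alpha_{0,k}$ denote the class modulo $m$ missing from $\alpha_{2,k},\dots,\alpha_{m,k}$. Given $\varepsilon$ and $k$, define $b_0,\dots,b_m\in\{0,\dots,m-1\}$ by
\[
\alpha_{i,k}+b_ip^k\equiv\varepsilon\pmod m.
\]
Then $\{b_0,b_2,\dots,b_m\}=\{0,\dots,m-1\}$. Put $S_k(\alpha)=\{\varepsilon;b_0<b_1\}$.

For $n\equiv\varepsilon\pmod m$, we have $a_i=\alpha_{i,k}+b_ip^k$ in (\ref{eq:val}). Write $s=\lfloor r/p^k\rfloor$, and let $[\,\cdot\,]$ be $1$ or $0$ according as the enclosed statement is true or false. Then
\[
E_k(n)\le s-\#\{i\ge1;b_i<s\}=[b_0<s]-[b_1<s]\le[\varepsilon\in S_k(\alpha)].
\]
If $n\equiv\alpha_1\pmod{p^k}$, then equality holds throughout. Indeed, in that case $r=a_1$ and $s=b_1$, and by admissibility $a_i<a_1$ if and only if $b_i<b_1$.

Put $N_\varepsilon(x)=\#\{k\le x;\varepsilon\in S_k(\alpha)\}$. We have shown that $\log|c_n|\le N_\varepsilon(\log n)$ for $n\ge1$. Since $N_\varepsilon(x+1)\le N_\varepsilon(x)+1$ and $\log\rho^n=-np^{-L}$, it follows that $\log|y_\varepsilon|_\rho\le N_\varepsilon(L)+O(1)$.

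Conversely, let $l=\lfloor L\rfloor$, and take $n\in[0,mp^l)$ congruent to $\varepsilon$ modulo $m$ and to $\alpha_1$ modulo $p^l$. The terms $k\le l$ of (\ref{eq:val}) add up to $N_\varepsilon(L)$, and $E_{l+1}(n)\ge-m$. For $k\ge l+2$ we have $E_k(n)=0$, because $a_1\ge n$ and $a_i\ge p^{k-1}>n$ for $i\ge2$. As $\rho^n\ge p^{-m}$, we obtain
\[
\log|y_\varepsilon|_\rho=N_\varepsilon(L)+O(1).
\]
The $y_\varepsilon$ have no monomial in common, and the norm of $(y,y',\dots,y^{(m-1)})$ lies between $|y|_\rho$ and $\rho^{1-m}|y|_\rho$. So $\sigma^{[m]}=\sum_\varepsilon N_\varepsilon(L)+O(1)$ by Lemma~\ref{lem:ed}~(ii). By (\ref{eq:end}), the same formula holds for $\gamma^{[m]}$.

We now choose $\alpha$. If the $\alpha_{i,k}$ $(i\ge1)$ are distinct modulo $m$, then $b_0=b_1$ and $S_k(\alpha)=\emptyset$. Otherwise, define $g\in\{1,\dots,m-1\}$ by $gp^k\equiv\alpha_{0,k}-\alpha_{1,k}\pmod m$. Then $b_1\equiv b_0+g$, and
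\[
S_k(\alpha)=\alpha_{0,k}+p^k\{0,\dots,m-1-g\}.
\]
As $m\le3$, every non-empty proper subset has this form for suitable distinct classes $\alpha_{0,k}$ and $\alpha_{1,k}$. So it suffices to prescribe the classes of the $\alpha_{i,k}$ modulo $m$. This can be done inductively, taking the digits of $\alpha_1$ in $[0,m-1]$, those of $\alpha_2$ in $[m-1,2m-2]$, and, if $m=3$, those of $\alpha_3$ in $[1,3]$. The resulting $\alpha$ is admissible, with $S_k(\alpha)=S_k$.

The adjoint of $\theta$ is $-\theta-1$. So the adjoint equation is (\ref{eq:hyp}) with parameters
\[
\alpha_1^*=-1-\alpha_2,\qquad\alpha_2^*=-1-\alpha_1,\qquad\alpha_3^*=-1-\alpha_3\ \ (\text{if }m=3).
\]
The map $x\mapsto-1-x$ replaces each digit $a$ by $p-1-a$, so $\alpha^*$ is admissible too. Passing to $\alpha^*$ keeps distinct classes distinct and replaces $g$ by $m-g$. This gives the formula for $\gamma^{*[m]}$. Finally, the adjoint equation defines the dual differential module, so $\gamma_m^*=\gamma_m+O(1)$ by Lemma~\ref{lem:dual}.
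\end{proof}

\subsection*{Proof of Theorem~\ref{thm:rat}~(ii) and (iii)}

We call the set of $k$ with $j!\le k<(j+1)!$ an odd or even block according to the parity of $j$. Recall that $\gamma_1=o(L)$ for any solvable system, by (\ref{eq:Lyap}) and Lemma~\ref{lem:Robba}.

(ii) The inequalities are necessary by Main Theorem and part (i). Conversely, assume them. Apply Lemma~\ref{lem:hyp} with $m=2$. Choose the $S_k$ so that the sets $\{0\}$ and $\{1\}$ occur with frequencies
\[
(\mu_1,\ \lambda_2-\mu_1)\ \text{ in the odd blocks},\qquad(\lambda_2-\mu_2,\ \mu_2)\ \text{ in the even blocks},
\]
with bounded error on every interval within a block. The remaining $S_k$ are empty. Since $\lambda_2-\mu_2\le\mu_1$ and $\lambda_2-\mu_1\le\mu_2$, we get $\ord(y_0)=\mu_1$ and $\ord(y_1)=\mu_2$. These are the special slopes. Also $\gamma^{[2]}/L\to\lambda_2$, hence $\gamma_2/L\to\lambda_2$. So the generic slopes are $(0,\lambda_2)$.

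(iii) Apply Lemma~\ref{lem:hyp} with $m=3$. Let $S_k$ run periodically through
\[
\begin{array}{ll}
\{0\},\ \{1\},\ \{2\}&\text{in the odd blocks},\\
\{0,1\},\ \emptyset,\ \{1,2\},\ \emptyset,\ \{0,2\},\ \emptyset&\text{in the even blocks}.
\end{array}
\]
Each $\varepsilon$ occurs with frequency $1/3$ throughout. Hence $\mu=(\frac13,\frac13,\frac13)$ and $\gamma_2+\gamma_3=L+o(L)$.

When $L$ is the end of an odd block, $\gamma_2^*+\gamma_3^*=2L+o(L)$. So $\gamma_3=\gamma_3^*+O(1)\ge L-o(L)$. When $L$ is the end of an even block, $\gamma^{*[3]}=L/2+o(L)$. So $\gamma_3\le L/2+o(L)$, and $\gamma_2\ge L/2-o(L)$. By (\ref{eq:Lyap}), $\lambda_3\ge1$ and $\lambda_2\ge1/2$. Therefore
\[
\mu_1+\mu_2+\mu_3=1<3/2\le\lambda_1+\lambda_2+\lambda_3,
\]
and (L) fails. Adding trivial direct summands changes neither sum, and gives examples of every higher rank.\qed

\begin{thebibliography}{Dwo73b}
\bibitem[And08]{And}
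Y.~Andr\'e, Dwork's conjecture on the logarithmic growth of solutions of $p$-adic differential equations, Compos. Math. 144 (2008), 484--494.
\bibitem[BP02]{BP}
L.~Barreira and Ya.~Pesin, Lyapunov exponents and smooth ergodic theory, University Lecture Series 23, Amer. Math. Soc., 2002.
\bibitem[CT09]{CT}
B.~Chiarellotto and N.~Tsuzuki, Logarithmic growth and Frobenius filtrations for solutions of $p$-adic differential equations, J. Inst. Math. Jussieu 8 (2009), 465--505.
\bibitem[CT11]{CT2}
B.~Chiarellotto and N.~Tsuzuki, Log-growth filtration and Frobenius slope filtration of $F$-isocrystals at the generic and special points, Doc. Math. 16 (2011), 33--69.
\bibitem[Chr87]{Chr}
G.~Christol, Fonctions hyperg\'eom\'etriques born\'ees, Groupe d'\'etude d'analyse ultram\'etrique 14 (1986/87), exp.~8.
\bibitem[Dwo73a]{Dw}
B.~Dwork, On $p$-adic differential equations II, Ann. of Math. (2) 98 (1973), 366--376.
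\bibitem[Dwo73b]{Dw3}
B.~Dwork, On $p$-adic differential equations III, Invent. Math. 20 (1973), 35--45.
\bibitem[DR80]{DR}
B.~Dwork and P.~Robba, Effective $p$-adic bounds for solutions of homogeneous linear differential equations, Trans. Amer. Math. Soc. 259 (1980), 559--577.
\bibitem[Fal89]{Fal}
G.~Faltings, Crystalline cohomology and $p$-adic Galois-representations, in: Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25--80.
\bibitem[Kat79]{Kat}
N.~Katz, Slope filtration of $F$-crystals, Ast\'erisque 63 (1979), 113--163.
\bibitem[Ked10]{pde}
K.~Kedlaya, $p$-adic differential equations, Cambridge Studies in Advanced Mathematics 125, Cambridge Univ. Press, 2010.
\bibitem[Ohk15]{Ohk15}
S.~Ohkubo, A note on logarithmic growth Newton polygons of $p$-adic differential equations, Int. Math. Res. Not. (2015); arXiv:1312.7789.
\bibitem[Ohk18]{Ohk18}
S.~Ohkubo, A note on logarithmic growth of solutions of $p$-adic differential equations without solvability, arXiv:1801.00771.
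\bibitem[Ohk21]{Ohk21}
S.~Ohkubo, Logarithmic growth filtrations for $(\varphi,\nabla)$-modules over the bounded Robba ring, Compos. Math. 157 (2021); arXiv:1809.04065 (we refer to the arXiv version).
\bibitem[Rob75]{Rob}
P.~Robba, On the index of $p$-adic differential operators I, Ann. of Math. (2) 101 (1975), 280--316.
\end{thebibliography}
\end{document}
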